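\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Ba}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calA}{\mathcal{A}}

\title[Singular L\'evy noise and the Kakeya conjecture]{On integrability of the heat kernel for SDE driven by singular L\'evy noise, and the Kakeya conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

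\begin{document}

\begin{abstract}
We consider an SDE in $\R^d$ with a uniformly continuous non-degenerate coefficient, driven by a possibly singular L\'evy noise, such as the cylindrical $\alpha$-stable process. Its heat kernel is known to be unbounded in general. We determine for which $q$ it must belong to $L^q$: the critical exponent is expressed exactly through the Nikodym maximal function. This exponent equals $d/(d-1-\alpha)_+$ if $d=2$ or $\alpha\ge3/4$. It has the same value for all $d,\alpha$ in the class of smooth coefficients which are constant near infinity. For H\"older coefficients, the validity of this formula for all $\alpha$ is equivalent to the Kakeya maximal conjecture in $\R^d$. In the dual range of exponents we identify the domain of the $L^p$-generator and prove that the semigroup is analytic. The main tool is a maximal inequality for the family of all frozen generators.
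\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the heat kernel $p_t(x,y)$ of the SDE
\begin{equation}\label{main}
dX_t=A(X_{t-})\,dZ_t,\qquad X_0=x\in\R^d,\quad d\ge2,
\end{equation}
where $A$ is bounded and non-degenerate, and $Z$ is a symmetric L\'evy process. The model to keep in mind is the \emph{cylindrical $\alpha$-stable} process, whose coordinates are independent copies of a symmetric $\alpha$-stable process. Every jump of $X$ is then made along one of $d$ lines through the current position, and these lines are selected by the coefficient.

Kulczycki, Kulik \& Ryznar \cite{KKR} proved, for H\"older coefficients and a wide class of cylindrical noises, that $p_t(x,\cdot)$ is close in $L^1$ to the density of $x+A(x)Z_t$ for small $t$. Their $L^\infty$ estimate needs an additional hypothesis: composition with the maps $x\mapsto x+A(x)z$ has to be bounded in $L^1$. Some hypothesis is indeed necessary, since for $\alpha\le d-1$ the kernel can be unbounded \cite{KRS,KKS}. This leaves open the basic question of how singular the heat kernel can be. For which $p$ does $p_t(x,\cdot)$ belong to $L^{p'}$, $1/p+1/p'=1$? To our knowledge, the available general results do not go beyond $p>d/\alpha$; see \cite[Theorem~1.2]{KRS}.

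The following heuristic indicates the answer. Let $f\ge0$ be roughly constant on balls of radius $\delta$. The process spends a time of order $\delta^\alpha$ in such a ball. Thus the paths which make a long jump in the time interval $[t-\delta^\alpha,t]$ contribute to $\E f(X_t)$ about $\delta^\alpha$ times an average of $f$ along a line. A rough coefficient can select, at every point, the line with the largest average. The result of this selection is the Nikodym maximal function $N_\delta f$. One may therefore guess that the dividing line is $\|N_\delta\|_{L^p\to L^p}\approx\delta^{-\alpha}$.

We prove that this guess is correct in both directions. The consequences are as follows.
\begin{itemize}
\item If $d=2$, or $\alpha\ge3/4$, then for every uniformly continuous $A$ the kernel belongs to $L^q$ for all $1\le q<d/(d-1-\alpha)_+$, with the same order of the norm as for a constant coefficient. This exponent cannot be increased.
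\item The same holds for all $d$ and $\alpha$ if $A$ is smooth and constant near infinity.
\item For any fixed $\gamma\in(0,1)$, the Kakeya maximal conjecture in $\R^d$ holds if and only if the kernel belongs to $L^{d/(d-1)}_{loc}$ for all $\alpha$ and all $\gamma$-H\"older coefficients.
\end{itemize}
The upper bounds are derived from a Calder\'on--Zygmund estimate for the generator, valid in the same optimal range of $p$. They cover all non-degenerate symmetric stable noises and many noises with weak scaling. We do not treat coordinates of different orders, and we prove no new Kakeya estimate.

Section \ref{s2} contains the assumptions, the results, examples and a discussion of earlier work. In Section \ref{s3} we reduce the upper bounds to three analytic estimates, which are proved in Sections \ref{s4} and \ref{s5}. The counterexamples are constructed in Section \ref{s6}.

\section{Main results}\label{s2}

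\subsection{Assumptions}
Let $Z$ be a symmetric pure jump L\'evy process in $\R^d$ with L\'evy measure $\mu\ne0$. Its characteristic exponent and Pruitt function are
$$
\psi(\xi)=\int(1-\cos\xi\cdot z)\,\mu(dz),\qquad h(r)=\int(1\wedge|z|^2r^{-2})\,\mu(dz).
$$
The function $h$ decreases and $r^2h(r)$ increases. We write $\Sp$ for the unit sphere and $\Ba(x,r)$ for open balls. Our assumptions are the following.

\medskip\noindent\textbf{(A)} (Lower scaling and non-degeneracy.) For some $\alpha\in(0,2)$ and $C_1,C_2>0$,
$$
h(\lambda r)\ge C_1\lambda^{-\alpha}h(r),\quad r>0,\ 0<\lambda\le1;\qquad \psi(\xi)\ge C_2h(1/|\xi|),\quad|\xi|\ge1.
$$

\noindent\textbf{(B)} (Radial regularity.) For every $r>0$ there is a measure $\sigma_r$ on $\Sp$, of mass at most $C_3h(r)$, such that for all Borel $g\ge0$
$$
\int_{r/2<|z|\le r}g\,d\mu\le\int_\Sp\frac1r\int_0^rg(s\theta)\,ds\,\sigma_r(d\theta).
$$

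\noindent\textbf{(C)} The function $A$ is uniformly continuous and, for some $\Lambda\geq 1$, takes its values in the set of matrices $\calM=\{B:|B|\le\Lambda,\ |B^{-1}|\le\Lambda\}$.

\medskip
Put $r_t=1\wedge h^{-1}(1/t)$ and $h_k=h(2^{-k})$. The formal generator of \eqref{main} is
$$
L_Au(x)=\mathrm{P.V.}\int\big(u(x+A(x)z)-u(x)\big)\,\mu(dz).
$$
Fix a smooth radial $\varphi$ with $1_{\{|\xi|\le1\}}\le\varphi\le1_{\{|\xi|\le2\}}$. Let $\Delta_0$ and $\Delta_k$, $k\ge1$, be the Fourier multipliers with symbols $\varphi(\xi)$ and $\varphi(2^{-k}\xi)-\varphi(2^{1-k}\xi)$. For $1<p<\infty$, let $H_p$ be the Banach space of $u\in L^p$ with finite norm
$$
\|u\|_{H_p}=\Big\|\Big(\sum_{k\ge0}|h_k\Delta_ku|^2\Big)^{1/2}\Big\|_p .
$$
For $\alpha$-stable noise this is the Bessel potential space $H^{\alpha,p}$.

Next, we recall the maximal functions. Let $T^\delta_\theta(x)$ be the tube of length $1$ and radius $\delta$, with centre $x$ and direction $\theta$. The \emph{Nikodym maximal function} and its growth exponent are
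$$
N_\delta f(x)=\sup_{\theta\in\Sp}\frac1{|T_\theta^\delta(x)|}\int_{T_\theta^\delta(x)}|f|,\qquad
\kappa(p)=\limsup_{\delta\to0}\frac{\log\|N_\delta\|_{L^p\to L^p}}{\log(1/\delta)} .
$$
By interpolation, $\kappa$ is a convex function of $1/p$. Since $\kappa(\infty)=0$, the function $p\kappa(p)$ is non-increasing. The trivial $L^1$ bound and testing on balls give
$$
(d/p-1)_+\le\kappa(p)\le(d-1)/p .
$$
Taking the supremum in $x$ instead of $\theta$, one gets the \emph{Kakeya maximal function} $f^*_\delta(\theta)$. The \emph{Kakeya maximal conjecture} states that $\|f_\delta^*\|_{L^p(\Sp)}\le c_\eps\delta^{1-d/p-\eps}\|f\|_p$ for $1\le p\le d$ and $\eps>0$. Tao \cite{Ta} showed that this estimate for a given $p$ implies $\kappa(p)=d/p-1$, and that the conjecture is equivalent to its Nikodym counterpart $\kappa(d)=0$. By C\'ordoba \cite{Co}, Wolff \cite{Wo} and Katz \& Tao \cite{KT},
\begin{equation}\label{known}
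\kappa(p)=\frac dp-1\qquad\text{for }\ 1\le p\le\max\Big\{\frac{d+2}2,\frac{4d+3}7\Big\}.
\end{equation}
We use only these classical ranges. Finally, put
$$
p_*=\inf\{p\ge1:\kappa(p)<\alpha\},\qquad p_0=\max\Big\{1,\frac d{1+\alpha}\Big\}\le p_* .
$$
Monotonicity of $p\kappa(p)$ shows that $\kappa(p)<\alpha$ for $p>p_*$, and $\kappa(p)>\alpha$ for $1\le p<p_*$.

\subsection{Main statements}

\begin{theorem}\label{t1}
Assume \textbf{(A)}, \textbf{(B)}, \textbf{(C)}. Then \eqref{main} has a unique weak solution for every $x$. It is a Markov process with a transition density $p_t(x,y)$. For every $p\in(p_*,\infty)$ the following holds.
\begin{itemize}
\item[(a)] The transition semigroup $P_t$ extends to a strongly continuous analytic semigroup in $L^p$, whose generator is $L_A$ with the domain $H_p$. In particular, $\|u\|_{H_p}\le c(\|L_Au\|_p+\|u\|_p)$ for $u\in H_p$.
\item[(b)] For all $t>0$ and $x\in\R^d$,
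\begin{equation}\label{hk}
\|p_t(x,\cdot)\|_{p'}\le c\,r_t^{-d/p}.
\end{equation}
\end{itemize}
\end{theorem}

For more regular coefficients one can say more.

\begin{theorem}\label{t2}
Assume \textbf{(A)}, \textbf{(B)}, \textbf{(C)}.
\begin{itemize}
\item[(a)] If $A$ is $C^\infty$ and is constant outside a compact set, then the conclusions of Theorem \ref{t1} hold for all $p\in(p_0,\infty)$.
\item[(b)] If $A$ is H\"older continuous and $\alpha>d-1$, then \eqref{hk} holds also for $p=1$.
\end{itemize}
\end{theorem}

The next theorem shows that both $p_0$ and $p_*$ are optimal.

\begin{theorem}\label{t3}
Let $Z$ be cylindrical $\alpha$-stable, and let $1<p<\infty$. In each of the two cases below there is a coefficient $A$ of the indicated regularity, satisfying \textbf{(C)} and equal to the identity matrix outside a compact set, such that
$$
p_t(x,\cdot)\notin L^{p'}(\Ba(0,4))\qquad\text{for all }t>0,\ x\in\R^d :
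$$
\begin{itemize}
\item[(a)] $p\le d/(1+\alpha)$, with $A\in C^\infty$;
\item[(b)] $\gamma\in(0,1)$ and $\alpha<(1-\gamma)\kappa(p)$, with $A\in C^\gamma$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{c1}
Let $Z$ be cylindrical $\alpha$-stable. Let $q_*$ be the supremum of those $q$ for which $p_t(x,\cdot)\in L^q_{loc}$ for all $t,x$ and all H\"older continuous $A$ satisfying \textbf{(C)}. Then $q_*=p_*'$. Moreover,
$$
q_*=\frac d{(d-1-\alpha)_+}\qquad\text{whenever}\quad\alpha\ge\min\Big\{\frac{d-2}{d+2},\frac{3(d-1)}{4d+3}\Big\};
$$
in particular, whenever $d=2$ or $\alpha\ge3/4$.
\end{corollary}

\begin{proof}
For $1<p<p_*$, Theorem \ref{t3}(b) applies with a small $\gamma$. Together with Theorem \ref{t1} this gives $q_*=p_*'$. The condition on $\alpha$ puts $p_0$ in the range \eqref{known}. Then $\kappa(p_0)\le\alpha$, so $\kappa(p)\le\alpha p_0/p<\alpha$ for $p>p_0$, and $p_*=p_0$.
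\end{proof}

\begin{corollary}\label{c2}
Fix $d\ge2$ and $\gamma\in(0,1)$. The following statements are equivalent.
\begin{itemize}
\item[(i)] The Kakeya maximal conjecture holds in $\R^d$.
\item[(ii)] For all $\alpha$ and all models satisfying \textbf{(A)}, \textbf{(B)}, \textbf{(C)}, estimate \eqref{hk} holds for every $p\in(p_0,\infty)$.
\item[(iii)] For every cylindrical stable noise and every $A\in C^\gamma$ satisfying \textbf{(C)}, one has $p_1(0,\cdot)\in L^{d/(d-1)}_{loc}$.
\end{itemize}
\end{corollary}

\begin{proof}
If $\kappa(d)=0$, then $\kappa(p)=(d/p-1)_+$ by convexity, so $p_*=p_0$ and (ii) follows. Since $d>p_0$, (ii) implies (iii). If $\kappa(d)>0$, then Theorem \ref{t3}(b) with $p=d$ and a small $\alpha$ contradicts (iii).
\end{proof}

\begin{remark}
In the setting of Theorem \ref{t1}, let the coordinates of $Z$ be i.i.d.\ and let $A$ be H\"older continuous. Denote by $\tilde p_t(x,\cdot)$ the density of $x+A(x)Z_t$. By \cite[Theorem~2.1]{KKR}, $\|p_t(x,\cdot)-\tilde p_t(x,\cdot)\|_1\le ct^{\eps_0}$. Interpolating this with \eqref{hk} for an exponent between $p_*$ and $p$, we get, for some $\eps>0$,
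$$
\|p_t(x,\cdot)-\tilde p_t(x,\cdot)\|_{p'}\le c\,t^\eps r_t^{-d/p},\qquad p>p_* .
$$
Thus the decomposition from \cite{KKR} is valid in the optimal range of norms, with no hypothesis on the maps $x\mapsto x+A(x)z$.
\end{remark}

\subsection{Examples}

\begin{example}
Conditions \textbf{(A)} and \textbf{(B)} hold for every symmetric $\alpha$-stable process whose spectral measure is not carried by a hyperplane. Here $r_t\asymp1\wedge t^{1/\alpha}$. They also hold if the coordinates of $Z$ are i.i.d., have a L\'evy density which is non-increasing on $(0,\infty)$, and $h$ has the lower scaling property; for the bound on $\psi$ see \cite[Lemma~4.1]{KKR}. This includes truncated, tempered and relativistic stable coordinates.

For $\alpha=1/2$, the condition $p>d/\alpha$ gives $p_t(x,\cdot)\in L^q$ for $q<4/3$ if $d=2$, and for $q<6/5$ if $d=3$. For the cylindrical stable noise the exact ranges are $q<4$ and $q<2$.
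\end{example}

The gain from $d/\alpha$ to $d/(1+\alpha)$ is caused by averaging along lines. The next example shows that it disappears without \textbf{(B)}.

\begin{example}\label{ex}
Under \textbf{(A)} and \textbf{(C)} alone, Theorem \ref{t1} holds with $d/\alpha$ in place of $p_*$; see Remark \ref{noB}. Consider a discretized stable noise, as in \cite[Example~2.4]{KKR}:
$$
\mu=\sum_{i=1}^d\sum_{k\ge0}2^{\alpha k}\big(\delta_{2^{-k}e_i}+\delta_{-2^{-k}e_i}\big).
$$
It satisfies \textbf{(A)}, and \eqref{hk} fails for $p=d/\alpha$ and a suitable smooth $A$. This is verified in Appendix \ref{sA}.
\end{example}

\subsection{Literature overview}
Bass \& Chen \cite{BC} proved weak uniqueness for cylindrical stable noise and continuous $A$. Their proof rests on an $L^p$ estimate for a maximal Fourier multiplier, with $p$ sufficiently large; see also Chen \& Zhang \cite{CZ}. Our Proposition \ref{pmax} is an estimate of that kind in the optimal range. For diagonal $A$ the heat kernel has two-sided pointwise bounds \cite{KR}. For general Lipschitz $A$ and $\alpha<1$, Kulczycki, Ryznar \& Sztonyk \cite{KRS} bounded $P_tf$ by $\|f\|_1^{1/p}\|f\|_\infty^{1-1/p}$ for $p>d/\alpha$. They also discovered that the kernel can be unbounded; this effect was studied further by Knopova, Kulik \& Schilling \cite{KKS}. Theorem \ref{t3}(a) is a quantitative version of their example, and Theorem \ref{t2}(b) is close to the integral criteria for boundedness in \cite{KKS}. For existence and Besov regularity of densities see \cite{DF,FJR,CHZ}. Nikodym's classical construction is cited in the recent work of Bux \& Hepp \cite{BH} on quadratic forms with singular jump measures. We are not aware of an earlier link between these heat kernels and Kakeya-type estimates.

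Several tools are borrowed. The perturbation scheme in Section \ref{s3} goes back to Stroock \& Varadhan \cite{SV}. Passing from one scale to all scales with a logarithmic loss is an idea of Carbery \cite{Ca} and Seeger \cite{Se}, and martingale inequalities were applied to maximal multipliers in \cite{GHS,De}. Lemma \ref{lros} is proved by Burkholder's good-$\lambda$ method \cite{Bu}. Lemma \ref{lpoly} uses the Jacobian and B\'ezout argument known from Katz \& Rogers \cite{KaR}. The random translations in Lemma \ref{lper} follow Sawyer \cite{Sa}.

\section{Road map to the proofs}\label{s3}

Constants $c,c'$ may depend on the model and on the exponents, and may change from line to line. In Sections \ref{s3}--\ref{s5} we assume \textbf{(A)}, \textbf{(B)}, \textbf{(C)}.

\subsection{Three estimates}
Let $\calD$ be the class of smooth functions which are integrable together with all their derivatives. It is stable under convolution with finite measures. It is dense in $H_p$, since $\sum_{k\le m}\Delta_ku\to u$ in $H_p$, and these sums lie in $W^{3,p}\subset H_p$. Operators are defined on $\calD$ and extended by continuity.

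Write $L_A=L_A^\circ+J_A$, where the two terms correspond to $|z|\le1$ and $|z|>1$. The same notation is used for a constant matrix $B$. We call a sublinear map $T$ with values in an $L^p$ space \emph{negligible} if
$$
\|Tu\|_p\le\eps\|u\|_{H_p}+c_\eps\|u\|_p\qquad\text{for every }\eps>0 .
$$
All maps below satisfy $|Tu|\le\sum_k|T\Delta_ku|$. For them it is sufficient that
\begin{equation}\label{negl}
\|T\Delta_ku\|_p\le a_k\|\Delta_ku\|_p,\qquad\sum_ka_k/h_k<\infty .
\end{equation}

\begin{lemma}\label{lconst}
Let $1<p<\infty$, $B\in\calM$, $s\in[0,1]$ and $\calL_{s,B}=(1-s)L_I^\circ+sL_B^\circ$. Then $\|\calL_{s,B}u\|_p\le c\|u\|_{H_p}$. For $\operatorname{Re}\lambda\ge1$ the operator $\lambda-\calL_{s,B}:H_p\to L^p$ is invertible, its inverse is the convolution with a finite measure, and
$$
|\lambda|\|u\|_p+\|u\|_{H_p}\le c\|(\lambda-\calL_{s,B})u\|_p .
$$
The constant does not depend on $B,s,\lambda$.
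\end{lemma}

\begin{proposition}\label{pmax}
Let $p_*<p<\infty$. The map $u\mapsto\sup_{B\in\calM}|J_Bu|$ is negligible, and for some $\vartheta>0$ and all $\eta>0$
$$
\Big\|\sup_{B\in\calM}|L_B^\circ u|\Big\|_p\le c\|u\|_{H_p},\qquad
\Big\|\sup_{B,B'\in\calM,\ |B-B'|\le\eta}|L_B^\circ u-L_{B'}^\circ u|\Big\|_p\le c\eta^\vartheta\|u\|_{H_p}.
$$
\end{proposition}

For $p>p_*$, this proposition and \textbf{(C)} imply the following property.

\medskip\noindent\textbf{(K$_p$)} The operator $J_A$ is negligible, $L_A^\circ:H_p\to L^p$ is bounded, and
$$
\omega(\rho):=\sup_{|w|\le\rho}\|L_A^\circ-L^\circ_{A(\cdot-w)}\|_{H_p\to L^p}\to0,\qquad\rho\to0 .
$$

\begin{proposition}\label{psmooth}
If $A$ is $C^\infty$ and constant outside a compact set, then \textbf{(K$_p$)} holds for all $p\in(p_0,\infty)$.
\end{proposition}

In the rest of this section we assume that \textbf{(K$_q$)} holds for all $q\in[p,\infty)$, and deduce the conclusions of Theorem \ref{t1} for this $p$. This proves Theorems \ref{t1} and \ref{t2}(a).

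\subsection{Functional analytical framework}
Put $\calL_s=(1-s)L_I^\circ+sL_A$. We claim that, for some $\lambda_0$,
\begin{equation}\label{apriori}
|\lambda|\|u\|_p+\|u\|_{H_p}\le c\|(\lambda-\calL_s)u\|_p,\qquad\operatorname{Re}\lambda\ge\lambda_0,\quad s\in[0,1].
\end{equation}
Take $\rho\le1$ and $\chi\in C_c^\infty(\Ba(0,\rho))$ with $\|\chi\|_p=1$, and put $\chi_y=\chi(\cdot-y)$. Let $B=A(y)$ or $B=I$. The commutator $L_B^\circ(\chi_yu)(x)-\chi_y(x)L_B^\circ u(x)$ equals
$$
u(x)L_B^\circ\chi_y(x)+\int_{|z|\le1}\big(\chi_y(x+Bz)-\chi_y(x)\big)\big(u(x+Bz)-u(x)\big)\,\mu(dz),
$$
and vanishes for $|x-y|>1+\Lambda$. Regard it as a map of $u$ into $L^p(dx\,dy)$. Apply Minkowski's inequality in $z$, integrate first in $x$ and then in $y$, and use $\|\nabla\Delta_ku\|_p\le c2^k\|\Delta_ku\|_p$. This gives \eqref{negl} with
$$
a_k=c_\rho\Big(1+\int_{|z|\le1}|z|(1\wedge2^k|z|)\,\mu(dz)\Big)\le c_\rho\big(2^{-k/2}+2^{-\alpha k/2}\big)h_k ;
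$$
for the last inequality, split the integral at $|z|=2^{-k/2}$. So the commutator is negligible.

Apply Lemma \ref{lconst} to $\chi_yu$ with $B=A(y)$, bound $\|L_I^\circ(\chi_yu)\|_p$ by $c\|\chi_yu\|_{H_p}$, and take the $L^p(dy)$ norm. After commuting $\chi_y$ with the operators we get, up to negligible terms,
$$
|\lambda|\|u\|_p+\|L_I^\circ u\|_p\le c\|(\lambda-\calL_s)u\|_p+c\big\|\chi_y(x)\big(L_A^\circ-L^\circ_{A(y)}\big)u(x)\big\|_{L^p(dx\,dy)},
$$
with $c$ independent of $\rho$. The substitution $y=x-w$ shows that the last norm is at most $\omega(\rho)\|u\|_{H_p}$. By Lemma \ref{lconst}, $\|u\|_{H_p}\le c(\|u\|_p+\|L_I^\circ u\|_p)$. Choosing first $\rho$, then $\eps$ in the negligible terms, and then $\lambda_0$, we obtain \eqref{apriori}.

The operator $\lambda-\calL_0$ is invertible. By the method of continuity, so is $\lambda-L_A:H_p\to L^p$. The resolvent bound \eqref{apriori} in a half-plane implies that $(L_A,H_p)$ generates a strongly continuous analytic semigroup $T_t$; see \cite[Section~2.1]{Lu}. In particular,
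\begin{equation}\label{analytic}
\|T_tf\|_p+t\|T_tf\|_{H_p}\le c\|f\|_p,\qquad0<t\le t_0:=1/h(1).
\end{equation}
The method of continuity also applies to the pair $H_p\cap H_q$, $L^p\cap L^q$. Hence the resolvents, and therefore the semigroups, constructed for different exponents agree.

\subsection{Identification of the weak solution}
A weak solution exists by the usual tightness argument, since $A$ is bounded and continuous. Let $X$ be any weak solution, with any initial law. Put $\tau(r)=1/(2(1+\Lambda^2)h(r))$. Doob's inequality for the small jumps shows that, for every finite stopping time $S$,
\begin{equation}\label{stay}
\Pp\big(|X_t-X_S|<r\text{ and }|Z_t-Z_{t-}|\le r\text{ for all }t\in(S,S+\tau(r)]\ \big|\ \mathcal F_S\big)\ge\tfrac12 .
\end{equation}
Fix a finite $q>\max\{p,d/\alpha\}$. Then $q>p_*$, and Bernstein's inequality shows that $H_q$ embeds into the bounded continuous functions. We claim that, for large $\lambda$,
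\begin{equation}\label{krylov}
\E\int_0^\infty e^{-\lambda t}|f(X_t)|\,dt\le c\|f\|_q .
\end{equation}
For $B_0\in\calM$ and $f\in\calD$ put
$$
u=(\lambda-L^\circ_{B_0})^{-1}f,\qquad g=\sup_{B\in\calM,\ |B-B_0|\le\eta}|L_Bu-L^\circ_{B_0}u| .
$$
By Lemma \ref{lconst} and Proposition \ref{pmax}, we can fix $\eta$ small and $\lambda$ large, independently of $B_0$ and $f$, so that $\|g\|_q\le\frac12\|f\|_q$. Let $Y_t=y+\int_0^tB_s\,dZ_s$, where $B_s\in\calM$ is predictable and $|B_s-B_0|\le\eta$. Put $m(f)=\E\int_0^\infty e^{-\lambda t}f(Y_t)\,dt$. For a mollifier $\zeta\ge0$, the It\^o formula for $u*\zeta$ gives
$$
|m(f*\zeta)|\le\|u\|_\infty+m(g*\zeta).
$$
The norm $K$ of the functional $f\mapsto m(f*\zeta)$ on $L^q$ is finite, and we have shown that $K\le c+K/2$. Removing the mollifier, we get $m(|f|)\le2c\|f\|_q$.

Choose $\rho$ such that $|A(x)-A(y)|\le\eta$ for $|x-y|\le\rho$. Let $S_0=0$ and
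$$
S_{n+1}=(S_n+1)\wedge\inf\{t>S_n:|X_t-X_{S_n}|>\rho\}.
$$
Conditionally on $\mathcal F_{S_n}$, the process $X$ on $[S_n,S_{n+1})$ coincides with a process $Y$ of the above type, with $B_0=A(X_{S_n})$. By \eqref{stay}, $\E e^{-\lambda S_n}$ decays geometrically. Summing over $n$ we get \eqref{krylov}.

By \eqref{krylov}, the identity $\E u(X_0)=\E\int_0^\infty e^{-\lambda t}(\lambda-L_A)u(X_t)\,dt$ extends from $\calD$ to $H_q$. Take $u=(\lambda-L_A)^{-1}f$ with $f\in\calD$. The map $t\mapsto T_tf$ is continuous and exponentially bounded in $H_q$, so uniqueness of the Laplace transform gives
$$
\E f(X_t)=\E\,T_tf(X_0),\qquad t\ge0 .
$$
Thus the initial law determines the one-dimensional distributions. Weak solutions correspond to solutions of the martingale problem \cite{Ku}. Uniqueness in law and the Markov property now follow from \cite[Theorems 4.4.2 and 4.4.6]{EK}. Moreover, $P_tf=T_tf$ everywhere for $f\in\calD$.

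\subsection{The heat kernel bound, and outline of the remaining proofs}
Let $t\le t_0$, and let $p\le q_1<q_2\le\infty$ satisfy $\beta:=d/q_1-d/q_2<\alpha$. By \textbf{(A)}, $th_k\ge C_1(2^kr_t)^\alpha$ when $2^kr_t\ge1$. Bernstein's inequality and \eqref{analytic} give
$$
\|T_tf\|_{q_2}\le c\sum_k2^{k\beta}\min\{1,(th_k)^{-1}\}\|f\|_{q_1}\le c\,r_t^{-\beta}\|f\|_{q_1}.
$$
A finite number $m$ of such steps leads from $p$ to $\infty$, and $r_{t/m}\ge cr_t$ by \textbf{(A)}. Hence $|P_tf(x)|\le cr_t^{-d/p}\|f\|_p$ for $f\in\calD$ and all $x$. By duality the density exists and satisfies \eqref{hk}. For $t>t_0$ use $P_t=P_{t-t_0}P_{t_0}$.

It remains to prove the three estimates. We split $L_B^\circ$ according to the ratio $2^j$ of the jump length to the wavelength $2^{-k}$. Each piece has relative mass at most $c2^{-\alpha j}$ and is dominated by a Nikodym maximal function with $\delta\asymp2^{-j}$. The difficulty is the sum over $k$. It is not absolutely convergent, and the supremum in $B$ has to be kept outside of it. We overcome this in Section \ref{s5} by a martingale inequality.

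\section{Frozen generators}\label{s4}

\subsection{Singular integrals}
We use the vector-valued Calder\'on--Zygmund theorem \cite[Theorem~5.6.1]{Gr}. Suppose that the convolution with an operator-valued kernel $K$ is bounded between Banach-valued $L^q$ spaces for one $q\in(1,\infty)$, with norm $M_0$, and that
$$
M_1=\sup_y\int_{|x|>2|y|}\|K(x-y)-K(x)\|\,dx<\infty .
$$
Then it is of weak type $(1,1)$ and of strong type $(p,p)$, $1<p<\infty$, with norms at most $c(d,p,q)(M_0+M_1)$.

It is enough to consider sequences $F=(F_k)_{k\ge0}$ with finitely many non-zero terms. We write $\|F\|_p$ for the norm in $L^p(\ell^2)$.

\begin{lemma}\label{lcz}
Let $j\ge0$. Suppose that $\widehat K_k$ is supported in $\{|\xi|\le2^{k+3}\}$ and, for $k\ge3$, in $\{|\xi|\ge2^{k-3}\}$. Suppose also that
$$
\int|K_k(x)|(1+2^{k-j}|x|)^{\alpha/2}dx\le M,\qquad k\ge0 .
$$
Then for $p,q\in(1,\infty)$ the following operators have norms at most $c(1+j)M$: the map $F\mapsto\sum_kK_k*F_k$ from $L^p(\ell^2)$ to $L^p$; its coordinatewise extension from $L^p(\ell^q(\ell^2))$ to $L^p(\ell^q)$; and the map $f\mapsto(K_k*f)_k$ from $L^p$ to $L^p(\ell^2)$.
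\end{lemma}

\begin{proof}
For $p=2$ the first map has norm at most $cM$ by Plancherel's theorem. Since $\|\nabla K_k\|_1\le c2^kM$, we have
$$
\sum_k\int_{|x|>2|y|}|K_k(x-y)-K_k(x)|\,dx\le cM\sum_k\min\{2^k|y|,1,(2^{k-j}|y|)^{-\alpha/2}\}\le c(1+j)M .
$$
The first claim follows. The second one holds for $p=q$ by Fubini's theorem, and then for all $p$ by the same kernel bound. The third one is dual to the first.
\end{proof}

\subsection{Decomposition}
Let $\phi_k$ be the kernel of $\Delta_k$, with $\phi_k=0$ for $k<0$. Put $\Phi_k=\phi_{k-1}+\phi_k+\phi_{k+1}$, so that $\Phi_k*\phi_k=\phi_k$. Let $S_i=\{2^{i-1}<|z|\le2^i\}$. By \textbf{(A)},
\begin{equation}\label{shell}
\mu(S_{j-k})\le4h(2^{j-k})\le c\,2^{-\alpha j}h_k,\qquad j\ge1,\ k\ge0 .
\end{equation}
For $|B|\le\Lambda$ define the kernels $K^j_{k,B}$, $0\le j\le k$, by
\begin{align*}
h_kK^0_{k,B}(x)&=\int_{|z|\le2^{-k}}\big(\Phi_k(x+Bz)-\Phi_k(x)-\nabla\Phi_k(x)\cdot Bz\big)\mu(dz)\\
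&\qquad-\mu(2^{-k}<|z|\le1)\,\Phi_k(x),\\
h_kK^j_{k,B}(x)&=\int_{S_{j-k}}\Phi_k(x+Bz)\,\mu(dz),\qquad 1\le j\le k .
\end{align*}
Put $U_{j,B}F=\sum_{k\ge j}K^j_{k,B}*F_k$. For $u\in\calD$ we have
\begin{equation}\label{decomp}
L_B^\circ u=\sum_{j\ge0}U_{j,B}F,\qquad\text{where }F_k=h_k\Delta_ku,\quad\|F\|_p=\|u\|_{H_p}.
\end{equation}
Lemma \ref{lcz} applies to $(K^j_{k,B})_k$ with $M=c2^{-\alpha j}$. It also applies to the derivatives of order $m$ in $B$, with $M=c_m2^{(m-\alpha)j}$. For $j\ge1$ this follows from \eqref{shell}, and for $j=0$ from Taylor's formula and $\int_{|z|\le2^{-k}}|z|^2\mu(dz)\le4^{-k}h_k$. In particular, for $1<p<\infty$,
\begin{equation}\label{fixedB}
\|U_{j,B}F\|_p\le c(1+j)2^{-\alpha j}\|F\|_p .
\end{equation}
Put $n=d^2+2$. The embedding $W^{n,1}\subset C^1$ on the ball $\{|B|\le\Lambda\}$ and Minkowski's inequality give the crude maximal bound
\begin{equation}\label{crude}
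\Big\|\sup_{|B|\le\Lambda}\big(|U_{j,B}F|+|\nabla_BU_{j,B}F|\big)\Big\|_p\le c\,2^{nj}\|F\|_p,\qquad1<p<\infty .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lconst}]
Boundedness follows from \eqref{decomp} and \eqref{fixedB}. Let $\pi_t$ be the convolution semigroup generated by $\calL_{s,B}$. We show that
\begin{equation}\label{moment}
\int|\phi_k*\pi_t(x)|(1+2^k|x|)^{\alpha/2}dx\le c\,e^{t/2-c'th_k},\qquad k\ge0,\ t\ge0 .
\end{equation}
By \textbf{(A)}, we can fix a large $R$ and then a large $k_0$, with $R2^{-k_0}\le1$, such that for $k\ge k_0$ and $|\xi|\ge2^{k-1}/\Lambda$
$$
\psi_k(\xi):=\int_{|z|\le R2^{-k}}(1-\cos\xi\cdot z)\,\mu(dz)\ge\psi(\xi)-2h(R2^{-k})\ge c\,h_k .
$$
Write $\pi_t=\pi_t'*\pi_t''$, where $\pi_t'$ has the exponent $\Psi(\xi)=(1-s)\psi_k(\xi)+s\psi_k(B^T\xi)$, and $\pi_t''$ is compound Poisson. Every derivative of $\xi\mapsto\Psi(2^k\xi)$ is $O(h_k)$ on $\{|\xi|\le2\}$. Hence every derivative of $\widehat\phi_k(2^k\xi)e^{-t\Psi(2^k\xi)}$ is $O(e^{-c'th_k})$, and the integral in \eqref{moment} with $\pi_t'$ in place of $\pi_t$ is at most $ce^{-c'th_k}$. Subadditivity of $r^{\alpha/2}$ and \eqref{shell} give
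$$
\int(1+2^k|x|)^{\alpha/2}\pi_t''(dx)\le1+ct\int_{|z|>2^{-k}}|2^kz|^{\alpha/2}\mu(dz)\le1+cth_k .
$$
The weight is submultiplicative, so \eqref{moment} follows for $k\ge k_0$. For $k<k_0$ its left-hand side is at most $c(1+t)$, because the jumps are bounded, and it suffices to decrease $c'$.

On $\calD$, the inverse of $\lambda-\calL_{s,B}$ is the convolution with $G=\int_0^\infty e^{-\lambda t}\pi_t\,dt$. By \eqref{moment}, Lemma \ref{lcz} applies to $K_k=h_k\phi_k*G$ with $j=0$ and $M=c$. So $u=G*f$ satisfies $\|u\|_{H_p}\le c\|f\|_p$. The bound on $|\lambda|\|u\|_p$ follows from $\lambda u=f+\calL_{s,B}u$.
\end{proof}

\section{Maximal estimates}\label{s5}

\subsection{A single scale}
Put $W_k(x)=2^{kd}(1+2^k|x|)^{-d-1}$. Then $|\Phi_k|+2^{-k}|\nabla\Phi_k|\le cW_k$, and
\begin{equation}\label{flat}
W_k(x+w)\le(1+2^k|w|)^{d+1}W_k(x).
\end{equation}
For $k\ge0$ and $i+k\ge1$ define
$$
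\calA_{i,k,B}f(x)=\int_{S_i}(W_k*f)(x+Bz)\,\mu(dz).
$$
For $f\ge0$, both $W_k*f$ and $\calA_{i,k,B}f$ inherit the property \eqref{flat}.

\begin{lemma}\label{lone}
For $1\le p<\infty$ and $\beta>\kappa(p)$,
$$
\Big\|\sup_{B\in\calM}\calA_{i,k,B}|f|\Big\|_p\le c\,h(2^i)\,2^{\beta(i+k)}\|f\|_p .
$$
\end{lemma}

\begin{proof}
Let $g=W_k*|f|$ and $r=\Lambda2^i$. Since $\Lambda^{-1}\le|B\theta|\le\Lambda$, condition \textbf{(B)} gives
$$
\calA_{i,k,B}|f|(x)\le c\,h(2^i)\sup_{\theta\in\Sp}\frac1{2r}\int_{-r}^rg(x+s\theta)\,ds .
$$
By \eqref{flat}, the average over a segment is comparable with the average over the surrounding tube of radius $2^{-k}$. After a dilation, the supremum of the latter averages is a Nikodym maximal function with $\delta=2^{-k}/(2r)$.
\end{proof}

\begin{remark}\label{noB}
This is the only use of \textbf{(B)} in the proof of Theorem \ref{t1}. Without \textbf{(B)} the lemma holds for $\beta\ge d/p$, because \eqref{flat} gives $\sup_{\Ba(x,r)}g^p\le c2^{kd}\int_{\Ba(x,2r)}g^p$. The rest of the proof then works with $d/p$ in place of $\kappa(p)$.
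\end{remark}

\subsection{Summation over the scales}

\begin{lemma}\label{lros}
Let $1\le s<\infty$, let $\Theta$ be a set of $N\ge2$ elements, and let $(\mathcal G_m)_{m\ge0}$ be a finite filtration. For $m\ge1$ and $B\in\Theta$, let $v_{m,B}\in L^s$ be non-negative and $\mathcal G_m$-measurable. Put
$$
V=\max_B\sum_mv_{m,B},\qquad V'=\max_{m,B}v_{m,B}+\max_B\sum_m\E[v_{m,B}\,|\,\mathcal G_{m-1}].
$$
Then $\|V\|_s\le c_s\log N\,\|V'\|_s$.
\end{lemma}

\begin{proof}
Fix $\lambda,K>0$. Let $\tau$ be the first index at which one of the $N$ partial sums exceeds $\lambda$; thus $\{\tau<\infty\}=\{V>\lambda\}$. Put $w_{m,B}=1\wedge(v_{m,B}/\lambda)$ and
$$
Y_B=\exp\sum_{m>\tau}\big(w_{m,B}-2\E[w_{m,B}\,|\,\mathcal G_{m-1}]\big).
$$
Since $e^w\le1+2w$ on $[0,1]$, successive conditioning gives $\E[Y_B;\tau<\infty]\le\Pp(\tau<\infty)$. If $V'\le\lambda$, all the partial sums up to $\tau$ are at most $2\lambda$. If in addition $V>(K+4)\lambda$, then $Y_B>e^K$ for some $B$. Therefore
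$$
\Pp(V>(K+4)\lambda)\le\Pp(V'>\lambda)+Ne^{-K}\Pp(V>\lambda).
$$
Integrate against $\lambda^{s-1}d\lambda$, and take $K=c_s\log N$ such that $Ne^{-K}(K+4)^s\le1/2$.
\end{proof}

\begin{lemma}\label{lmulti}
For $1<p<\infty$, $\beta>\kappa(p)$ and $j\ge1$,
$$
\Big\|\sup_{B\in\calM}|U_{j,B}F|\Big\|_p\le c\,2^{(\beta-\alpha)j}\|F\|_p .
$$
\end{lemma}

\begin{proof}
Since $\beta>\kappa(p)$ is arbitrary, we may lose factors $2^{\eps j}$ with arbitrarily small $\eps$. Let $\Theta\subset\calM$ be a $2^{-(n+2)j}$-net with $2\le N\le c2^{d^2(n+2)j}$ points. By \eqref{crude}, replacing $\calM$ by $\Theta$ produces an error at most $c2^{-2j}\|F\|_p$.

\emph{The case $p\ge2$.} Put $g_{k,B}=K^j_{k,B}*F_k$. This function is unchanged by convolution with $\sum_{|l-k|\le2}\phi_l$. Lemma \ref{lcz}, applied to these kernels in $\ell^q(\Theta)$, gives
\begin{equation}\label{sq}
\Big\|\max_{B\in\Theta}|U_{j,B}F|\Big\|_p\le c_qN^{1/q}\Big\|\max_{B\in\Theta}\sum_{k\ge j}|g_{k,B}|^2\Big\|_{p/2}^{1/2}.
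\end{equation}
We choose $q$ so large that $N^{1/q}\le c2^{\eps j}$.

Let $E_k$ denote averaging over the dyadic cubes of side $2^{-k}$. Put
$$
G_{k,B}=h_k^{-1}\calA_{j-k,k,B}|F_k|,\qquad v_{k,B}=E_k(G_{k,B}^2).
$$
By \eqref{flat}, $|g_{k,B}|^2\le cG_{k,B}^2\asymp v_{k,B}$. Lemma \ref{lone}, \eqref{shell} and the inclusion $\ell^2\subset\ell^p$ yield
\begin{equation}\label{r1}
\Big\|\max_{k,B}v_{k,B}\Big\|_{p/2}\le c\Big(\sum_k\big\|\max_BG_{k,B}\big\|_p^p\Big)^{2/p}\le c\,2^{2(\beta-\alpha)j}\|F\|_p^2 .
\end{equation}
On the other hand, averaging on the scale of the jumps removes the dependence on $B$. Indeed, by the Cauchy--Schwarz inequality and \eqref{shell},
$$
G_{k,B}^2\le c\,2^{-\alpha j}h_k^{-1}\calA_{j-k,k,B}(|F_k|^2).
$$
Let $\zeta_k$ be the normalized indicator of $\Ba(0,(\sqrt d+\Lambda)2^{j-k})$. Since $|Bz|\le\Lambda2^{j-k}$ on $S_{j-k}$, we obtain
$$
E_{k-j}v_{k,B}=E_{k-j}(G_{k,B}^2)\le c\,2^{-2\alpha j}\,\zeta_k*W_k*|F_k|^2 .
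$$
The operator $f\mapsto\sup_k\zeta_k*W_k*|f|$ is dominated by the twice iterated Hardy--Littlewood maximal operator. Hence it is bounded in the dual space of $L^{p/2}$, and duality gives
\begin{equation}\label{r2}
\Big\|\max_B\sum_kE_{k-j}v_{k,B}\Big\|_{p/2}\le c\,2^{-2\alpha j}\|F\|_p^2 .
\end{equation}
Split the indices $k\ge j$ into the $j$ classes $\{l+mj:m\ge1\}$, $0\le l<j$. For each class apply Lemma \ref{lros} with $s=p/2$ on every unit dyadic cube, with $\mathcal G_m$ generated by the dyadic cubes of side $2^{-l-mj}$. By \eqref{r1} and \eqref{r2},
$$
\Big\|\max_B\sum_kv_{k,B}\Big\|_{p/2}\le c\,j^2\,2^{2(\beta-\alpha)j}\|F\|_p^2 .
$$
Together with \eqref{sq} this proves the lemma for $p\ge2$.

\emph{The case $p<2$.} Put $\bar K_k=\sup_{B\in\calM}(|K^j_{k,B}|+2^{-k}|\nabla K^j_{k,B}|)$. Lemma \ref{lone} with $p=1$, applied to the normalized indicator of $\Ba(0,2^{-k})$, gives $\|\bar K_k\|_1\le M:=c2^{(\kappa(1)+\eps-\alpha)j}$. Moreover,
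\begin{equation}\label{tail}
\bar K_k(x)\le c\,2^{-\alpha j}W_k(x),\qquad|x|\ge2\Lambda2^{j-k}.
\end{equation}
Consequently,
\begin{multline*}
\sum_k\int_{|x|>2|y|}\max_{B\in\Theta}|K^j_{k,B}(x-y)-K^j_{k,B}(x)|\,dx\\
\le cM\sum_k\min\{2^k|y|,1,(2^{k-j}|y|)^{-1}\}\le cjM .
\end{multline*}
By the first case, the operator $F\mapsto(U_{j,B}F)_{B\in\Theta}$ from $L^2(\ell^2)$ to $L^2(\ell^\infty)$ has norm at most $c2^{(\kappa(2)+\eps-\alpha)j}\le cM$. So it is of weak type $(1,1)$ with constant $cjM$. By \eqref{known}, $\kappa(p)$ is an affine function of $1/p$ for $1\le p\le2$. The Marcinkiewicz interpolation theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pmax}]
Fix $\beta\in(\kappa(p),\alpha)$. The first inequality follows from \eqref{decomp}, Lemma \ref{lmulti}, and \eqref{crude} for $j=0$. The same estimates bound the left-hand side of the second inequality by
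\begin{equation}\label{minsum}
c\sum_{j\ge0}\min\{\eta2^{nj},2^{(\beta-\alpha)j}\}\|u\|_{H_p}\le c\eta^\vartheta\|u\|_{H_p}.
\end{equation}
Finally, $|\Delta_ku|\le cW_k*|\Delta_ku|$, so Lemma \ref{lone} gives
\begin{equation}\label{big}
\Big\|\sup_{B\in\calM}|J_B\Delta_ku|\Big\|_p\le c\Big(1+\sum_{i\ge1}h(2^i)2^{\beta(i+k)}\Big)\|\Delta_ku\|_p\le c\,2^{\beta k}\|\Delta_ku\|_p .
\end{equation}
Since $h_k\ge c2^{\alpha k}$, condition \eqref{negl} holds.
\end{proof}

\subsection{Smooth coefficients}
Here the Nikodym estimate is replaced by the following one.

\begin{lemma}\label{lpoly}
Let $a:\R^d\to\R^d$ be a polynomial map of degree at most $m$, $m\ge 1$, with one constant coordinate. For $q\in(d,\infty)$, $r>0$ and Borel $g\ge0$,
$$
\int_{\R^d}\Big(\frac1{2r}\int_{-r}^rg(x+sa(x))\,ds\Big)^qdx\le c(d,q)\,m^d\,\|g\|_q^q .
$$
\end{lemma}

\begin{proof}
The derivative of $a$ has a zero eigenvalue. So the Jacobian of $x\mapsto x+sa(x)$ has the form $D(x,s)=\prod_{l=1}^{d-1}(1+s\lambda_l(x))$. For $0<b<1$, the integral $\int_{-1}^1|1+s\lambda|^{-b}ds$ is bounded in $\lambda\in\mathbb C$. Take $b=(d-1)/(q-1)$. By H\"older's inequality, the average of $|D(x,\cdot)|^{-1/(q-1)}$ over $[-r,r]$ is at most $c(d,q)$. Another application of H\"older's inequality bounds the left-hand side of the claim by
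$$
\frac c{2r}\int_{-r}^r\int_{\R^d}g(x+sa(x))^q\,|D(x,s)|\,dx\,ds .
$$
By B\'ezout's theorem, the equation $x+sa(x)=y$ has at most $m^d$ solutions with $D(x,s)\ne0$. It remains to apply the area formula.
\end{proof}

\begin{proof}[Proof of Proposition \ref{psmooth}]
We write $\calA_{i,k,A}$ and $U_{j,A}$ for the operators in which $B=A(x)$ is substituted at the point $x$. Fix $\beta$ with $(d/p-1)_+<\beta<\alpha$.

\emph{Step 1.} We show that
\begin{equation}\label{smoothone}
\|\calA_{i,k,A}f\|_p\le c\,h(2^i)2^{\beta(i+k)}\|f\|_p .
\end{equation}
Put $r=2^i$, $\delta=2^{-k}$ and $g=W_k*|f|$. Fix $q>d$, $\eps>0$, an integer $m\ge1/\eps$, and $\theta\in\Sp$. Let $a(x)=A(x)\theta$ and $Tg(x)=r^{-1}\int_0^rg(x+sa(x))\,ds$. Outside a fixed compact set, $T$ is the convolution with a probability measure. Cover this set by grid cubes $Q$ of side $\ell=c_0(r\wedge1)(\delta/r)^\eps$. If $c_0$ is small, then on each $Q$ some coordinate $a_l$ satisfies $|a_l|\ge c$.

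Let $a_Q$ be the Taylor polynomial of degree $m$ of $a/a_l$ at the centre of $Q$. Its $l$-th coordinate equals $1$, and $|a/a_l-a_Q|\le c\ell^m\le c\delta/r$ on $Q$. By \eqref{flat},
$$
Tg(x)\le\frac cr\int_{-\Lambda r}^{\Lambda r}g(x+sa_Q(x))\,ds,\qquad x\in Q .
$$
The right-hand side involves only the values of $g$ in the $cr$-neighbourhood of $Q$. These neighbourhoods overlap at most $c(r/\delta)^{\eps d}$ times; for $r>1$ this is a bound on the total number of cubes. Lemma \ref{lpoly} gives $\|Tg\|_q^q\le c(r/\delta)^{\eps d}\|g\|_q^q$, uniformly in $\theta$.

By \textbf{(B)} and Minkowski's inequality, the $L^q$ norm of $\calA_{i,k,A}$ is at most $ch(r)(r/\delta)^{\eps}$. By Lemma \ref{lone}, its $L^1$ norm is at most $ch(r)(r/\delta)^{d-1+\eps}$. If $p>d$, take $q=p$. Otherwise interpolate, with $q$ close to $d$. For small $\eps$ this gives \eqref{smoothone}. As in \eqref{big}, it follows that $J_A$ is negligible.

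\emph{Step 2.} We show that
\begin{equation}\label{smoothmulti}
\|U_{j,A}F\|_p\le c\,j\,2^{(\beta-\alpha)j}\|F\|_p,\qquad j\ge1 .
\end{equation}
Now put $\ell=2^{-(n+2)j}$. There are at most $cj$ indices $k$ with $2\Lambda2^{j-k}>\ell$, and they are handled by \eqref{smoothone}. So assume that $F_k=0$ for these $k$.

Partition $\R^d$ into cubes $Q$ of side $\ell$, and let $B_Q$ be the value of $A$ at the centre of $Q$. By \eqref{crude}, replacing $A$ by $B_Q$ on each $Q$ produces an error at most $c2^{-2j}\|F\|_p$. By \eqref{tail}, on $Q$ we have
$$
|U_{j,B_Q}F|\le|U_{j,B_Q}(1_{3Q}F)|+c\,2^{-\alpha j}\sum_k(1_{\{|\cdot|\ge\ell\}}W_k)*|F_k| .
$$
Apply \eqref{fixedB} to the first term and sum the $p$-th powers over $Q$. The last sum has $L^p$ norm at most $c\sum_k(2^k\ell)^{-1}\|F_k\|_p\le c\|F\|_p$. This proves \eqref{smoothmulti}.

Thus $L_A^\circ$ is bounded. The translates of $A$ satisfy \eqref{smoothmulti} with the same constant. Combining this with \eqref{crude}, as in \eqref{minsum}, we get $\omega(\rho)\to0$.
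\end{proof}

\subsection{Proof of Theorem \ref{t2}(b)}
Here $p_*=1$. Fix $\beta\in(d-1,\alpha)$ and a H\"older exponent $\gamma\le\alpha/2$ of $A$. Fix $y$, put $B=A(y)$, and let $\pi_s$ be generated by $L_B^\circ$. For $s\le t\le t_0$ define
$$
u_{k,s}=(\phi_k*\pi_s)(\cdot-y),\qquad g_{k,s}=(L_A-L_B^\circ)u_{k,s}.
$$
By \eqref{flat}, $|\nabla_BK^j_{k,B}|\le c2^{nj}W_k$ on $\{|B|\le\Lambda\}$. Hence
$$
|K^j_{k,A(x)}(w)-K^j_{k,B}(w)|\le c\,2^{nj}\big(|w|^\gamma+|x-w-y|^\gamma\big)W_k(w).
$$
Use this bound together with \eqref{moment}, and use Lemma \ref{lone} and \eqref{big} with $p=1$. We obtain, for some $\eps>0$,
$$
\|g_{k,s}\|_1\le c\,e^{-c'sh_k}\Big(2^{\beta k}+h_k\sum_{j\ge0}\min\{2^{nj-\gamma k},2^{(\beta-\alpha)j}\}\Big)\le c\,2^{-\eps k}h_ke^{-c'sh_k}.
$$
Bernstein's inequality gives $\|g_{k,s}\|_\infty\le c2^{kd}h_ke^{-c'sh_k}$ and $\|u_{k,t}\|_p\le c2^{kd/p'}e^{-c'th_k}$. So we can fix $p>1$ close to $1$ such that $\sum_k\int_0^t\|g_{k,s}\|_p\,ds\le c$. Also $\sum_k\|u_{k,t}\|_p\le cr_t^{-d/p'}$.

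Duhamel's formula in $L^p$ reads $P_tu_{k,0}=u_{k,t}+\int_0^tP_{t-s}g_{k,s}\,ds$. Therefore $f_m=\sum_{k\le m}\phi_k(\cdot-y)$ satisfies $\|P_tf_m\|_p\le cr_t^{-d/p'}$. By \eqref{hk}, $|P_{2t}f_m(x)|\le cr_t^{-d}$ for all $x,y,m$. As a function of $y$, $P_{2t}f_m(x)$ converges in $L^1$ to $p_{2t}(x,\cdot)$. Since $r_t\ge cr_{2t}$, this proves \eqref{hk} with $p=1$ for small times, and the semigroup property gives it for all times. \qed

\section{Accumulation of mass}\label{s6}

\subsection{Lower bounds produced by one jump}
For $g\ge0$ put $g^{(r)}(x)=\sup_{\Ba(x,r)}g$. Let $\tau(r)$ be as in \eqref{stay}, and let $S$ be the first time at which $Z$ has a jump larger than $r$. We apply \eqref{stay} at the time $S$, then the compensation formula, and then \eqref{stay} at the time $0$. This gives, for Borel $g\ge0$,
\begin{equation}\label{jump0}
\begin{aligned}
P_{\tau(r)}g^{(r)}(x)&\ge\tfrac12\E_x[g(X_S);S\le\tau(r)]\\
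&\ge\frac{\tau(r)}4\inf_{y\in\Ba(x,r)}\int_{|z|>r}g(y+A(y)z)\,\mu(dz).
\end{aligned}
\end{equation}

In the rest of this section $Z$ is cylindrical $\alpha$-stable, so that $\tau(r)=cr^\alpha$. We write $x=(x_1,x')\in\R\times\R^{d-1}$ and use coefficients of the form
\begin{equation}\label{Ab}
A(x)e_1=(1,b(x)),\qquad A(x)e_i=e_i,\quad i\ge2,
\end{equation}
where $b$ is continuous, compactly supported, and $|b|\le1$. Then \textbf{(C)} holds with $\Lambda=2$.

\begin{lemma}\label{ljump}
For $0<r\le R$, $1\le i\le d$ and Borel $g\ge0$,
\begin{equation}\label{jump}
P_{\tau(r)}g^{(4r)}(x)\ge\frac{c\,r^\alpha}{R^{1+\alpha}}\inf_{y\in\Ba(x,r)}\int_{-R}^Rg(y+zA(y)e_i)\,dz .
\end{equation}
There is $c_1>0$ such that
\begin{equation}\label{reach}
\Pp_x(|X_{c_1r^\alpha}-w|<r)\ge c\,(r/R)^{d(1+\alpha)},\qquad|x-w|\le R .
\end{equation}
For every $t>0$ and $x$ there is $c_{t,x}>0$ such that
\begin{equation}\label{reach2}
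\Pp_x(|X_s-w|<r)\ge c_{t,x}\,r^{d(1+\alpha)},\qquad s\in[t/2,t],\quad|w|\le1,\quad r\le1 .
\end{equation}
\end{lemma}

\begin{proof}
In the integral in \eqref{jump}, the range $|z|\le r$ contributes at most $2rg^{(3r)}(x)$. By \eqref{stay}, this does not exceed $4rP_{\tau(r)}g^{(4r)}(x)$. By \eqref{jump0}, the infimum of the remaining part is at most $cR^{1+\alpha}r^{-\alpha}P_{\tau(r)}g^{(r)}(x)$. This proves \eqref{jump}.

To get \eqref{reach}, we adjust the coordinates one by one. Along the line $z\mapsto y+zA(y)e_i$ the speed is at most $2$, the $i$-th coordinate has unit speed, and the preceding coordinates are constant. Suppose that the current position $\bar x$ is within $O(R)$ of $w$. Apply \eqref{jump}, with a multiple of $R$, to the indicator of
$$
\{v:\ |v_i-w_i|\le r,\ \ |v_l-\bar x_l|\le r\text{ for }l<i,\ \ |v-w|\le CR\},
$$
where $C$ is large enough. We find that the following happens after the time $\tau(r)$ with probability at least $c(r/R)^{1+\alpha}$: the $i$-th coordinate is within $5r$ of $w_i$, the preceding ones have moved by at most $5r$, and the position is still within $O(R)$ of $w$. After $d$ such steps the distance to $w$ is at most $5d^{3/2}r$. Replacing $r$ by $r/(6d^{3/2})$ we get \eqref{reach}.

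Finally, choose $R\ge1$ such that $\Pp_x(\sup_{s\le t}|X_s|\le R-1)\ge1/2$. For small $r$, \eqref{reach2} follows from \eqref{reach} and the Markov property at the time $s-c_1r^\alpha$. For the other $r$ it follows by monotonicity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}(a)]
It is enough to consider $p=d/(1+\alpha)>1$. Let $\zeta$ be a smooth function with values in $[0,1]$, equal to $1$ on $\Ba(-e_1,1/4)$ and supported in $\Ba(-e_1,1/2)$. Take $b(x)=\zeta(x)x'/x_1$ in \eqref{Ab}. For $y\in\Ba(-e_1,1/4)$, the line $y+zA(y)e_1$ passes through the origin at $z=-y_1$. Apply \eqref{jump} with $R=2$ and $g=1_{\Ba(0,r)}$, and apply \eqref{reach2} to the ball $\Ba(-e_1,1/8)$. We obtain
$$
\Pp_x(|X_t|<5r)\ge c_{t,x}\,r^{1+\alpha}=c_{t,x}\,r^{d/p}\qquad\text{for small }r .
$$
If $p_t(x,\cdot)$ were in $L^{p'}$ near the origin, H\"older's inequality would make this probability $o(r^{d/p})$.
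\end{proof}

\subsection{From Nikodym configurations to H\"older coefficients}
We first spread a function on which $N_\delta$ is large over the whole space.

\begin{lemma}\label{lper}
Let $0<\beta<\kappa(p)$. There are arbitrarily small $\delta>0$ for which one can find a $\Z^d$-periodic continuous $f\ge0$ with $\|f^{(\delta)}\|_{L^p([0,1]^d)}\le1$ and the following property. For every $x\in\R^d$ there is $v(x)\in\R^{d-1}$, $|v(x)|\le\sqrt d$, such that
$$
\int_{-1}^1f\big(y+z(1,v(x))\big)\,dz\ge\delta^{-\beta},\qquad y\in\Ba(x,\delta).
$$
\end{lemma}

\begin{proof}
Fix $\beta'\in(\beta,\kappa(p))$ and a small $\delta$ with $\|N_\delta\|_{L^p\to L^p}>\delta^{-\beta'}$. Let $N_\delta'$ be the maximal function restricted to the directions with $\theta_1=\max_l|\theta_l|$. By the symmetry of the coordinates, its norm is at least $\delta^{-\beta'}/d$. The operator is local, so there is $f_0\ge0$ supported in $[0,1]^d$ with $\|f_0\|_p=1$ and $\|N_\delta'f_0\|_p\ge c\delta^{-\beta'}$.

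The function $N_\delta'f_0$ vanishes outside a fixed ball and is at most $c\delta^{1-d}$. By dyadic pigeonholing, there are $\lambda\ge1$ and a subset $E$ of a unit cube such that
$$
N_\delta'f_0>\lambda\ \text{ on }E,\qquad\lambda^p|E|\ge c\,\delta^{-\beta'p}/\log(1/\delta).
$$
Fix a periodic $\delta$-net in $\R^d$ with at most $c\delta^{-d}$ points per unit cube. Let $M=\lceil(d+1)|E|^{-1}\log(1/\delta)\rceil$, and let $\xi_1,\dots,\xi_M$ be independent and uniform in $[0,1]^d$. A given point is missed by all the sets $E+\xi_m+\Z^d$ with probability $(1-|E|)^M\le\delta^{d+1}$. So for some choice of the $\xi_m$ these sets cover the net.

Let $f_1$ be the maximum of the functions $f_0(\cdot-\xi_m-l)$, $m\le M$, $l\in\Z^d$. Then $\|f_1\|_{L^p([0,1]^d)}\le M^{1/p}$, and $N_\delta'f_1>\lambda$ on the net. Let $f_2(y)$ be the average of $f_1$ over $\Ba(y,4\delta)$. The function $f_2^{(\delta)}$ is dominated by a multiple of the average over $\Ba(y,5\delta)$, so $\|f_2^{(\delta)}\|_{L^p([0,1]^d)}\le c_2M^{1/p}$.

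Given $x$, take a point $x_0$ of the net with $|x-x_0|\le\delta$. Take a tube $T=T^\delta_\theta(x_0)$, with an admissible $\theta$, on which the average of $f_1$ exceeds $\lambda$. For $y\in\Ba(x,\delta)$ and $w\in T$, the set of $s\in[-1,1]$ with $|y+s\theta-w|<4\delta$ has measure at least $2\delta$. By Fubini's theorem, $\int_{-1}^1f_2(y+s\theta)\,ds\ge c\lambda$.

Put $v(x)=\theta'/\theta_1$ and $f=f_2/(c_2M^{1/p})$. Since $d^{-1/2}\le\theta_1\le1$, the integral in the statement is at least
$$
c\lambda M^{-1/p}\ge c\,\delta^{-\beta'}(\log(1/\delta))^{-2/p},
$$
which exceeds $\delta^{-\beta}$ for small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}(b)]
Choose $\beta<\kappa(p)$ and $\gamma'\in(\gamma,1)$ such that $\eps:=(1-\gamma')\beta-\alpha>0$. Fix pairwise disjoint balls $\Ba(w_m,2\rho_m)\subset\Ba(0,1)$, $m\ge1$. In the $m$-th ball we place a flattened copy of a configuration from Lemma \ref{lper}, with $\delta=\delta_m$ to be chosen.

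Put $\eta=\eta_m=\delta^{1/(1-\gamma')}$ and $Dx=(x_1,\eta^{-\gamma'}x')$. The map $D$ sends $\Ba(w,\eta)$ into $\Ba(Dw,\delta)$. Define
$$
g_m=(f\circ D)\,1_{\Ba(0,3)},\qquad b_w=\eta^{\gamma'}v(Dw).
$$
The function $g_m^{(\eta)}$ vanishes outside $\Ba(0,4)$, and periodicity of $f$ gives $\|g_m^{(\eta)}\|_p\le c$. Since $D(1,b_w)=(1,v(Dw))$, for small $\delta$ we have
\begin{equation}\label{lines}
\int_{-1}^1g_m\big(y+z(1,b_w)\big)\,dz\ge\delta^{-\beta},\qquad y\in\Ba(w,\eta)\cap\Ba(0,1).
\end{equation}
Let $\chi\in C_c^\infty(\Ba(0,1))$ equal $1$ on $\Ba(0,1/2)$. Put
$$
\Gamma_m=2\eta\Z^d\cap\Ba(w_m,\rho_m),\qquad b^m(y)=\sum_{w\in\Gamma_m}\chi\Big(\frac{y-w}\eta\Big)b_w .
$$
The summands have disjoint supports, so $\|b^m\|_{C^\gamma}\le c\eta^{\gamma'-\gamma}$. Choose $\delta_m$ so small that
$$
\|b^m\|_{C^\gamma}\le2^{-m},\qquad2\sqrt d\,\eta_m\le\rho_m,\qquad\rho_m^{d(1+\alpha)}\eta_m^{-\eps}\ge m .
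$$
Define $A\in C^\gamma$ by \eqref{Ab} with $b=\sum_mb^m$. Then $b=b_w$ on $\Ba(w,\eta_m/2)$ for every $w\in\Gamma_m$.

Fix $t,x$. Let $m$ be so large that $s=t-c_1(\eta/4)^\alpha-\tau(\eta/4)\ge t/2$, where $\eta=\eta_m$. We apply the Markov property in three stages.
\begin{itemize}
\item By \eqref{reach2}, $X_s\in\Ba(w_m,\rho_m/2)$ with probability at least $c_{t,x}\rho_m^{d(1+\alpha)}$.
\item Every point of this ball is within $\sqrt d\,\eta$ of some $w\in\Gamma_m$. By \eqref{reach}, after the time $c_1(\eta/4)^\alpha$ the process is in $\Ba(w,\eta/4)$ with probability at least $c$.
\item By \eqref{lines} and \eqref{jump} with $r=\eta/4$ and $R=1$, we have $P_{\tau(\eta/4)}g_m^{(\eta)}\ge c\eta^\alpha\delta^{-\beta}=c\eta^{-\eps}$ on $\Ba(w,\eta/4)$.
\end{itemize}
Hence $P_tg_m^{(\eta_m)}(x)\ge c_{t,x}\,m\to\infty$. The functions $g_m^{(\eta_m)}$ are bounded in $L^p$ and vanish outside $\Ba(0,4)$. Therefore $p_t(x,\cdot)\notin L^{p'}(\Ba(0,4))$.
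\end{proof}

\appendix

\section{Estimates for Example \ref{ex}}\label{sA}

Summing geometric series we get $h(r)\asymp\min\{r^{-\alpha},r^{-2}\}$. For $|\xi|\ge1$, take the coordinate $\xi_i$ of the largest modulus and the smallest $k\ge0$ with $2^{-k}|\xi_i|\le1$. Then $\psi(\xi)\ge2^{\alpha k}(1-\cos2^{-k}\xi_i)\ge c|\xi|^\alpha$. Thus \textbf{(A)} holds.

Let $\zeta$ be as in the proof of Theorem \ref{t3}(a). Put $A(x)e_1=e_1-\zeta(x)(x+e_1)$, and $A(x)e_i=e_i$ for $i\ge2$. Then $|A-I|\le1/2$, and the jump $z=e_1$ sends the whole ball $\Ba(-e_1,1/4)$ to the origin. Fix $t\le\tau(1/8)$. By \eqref{stay}, and by \eqref{jump0} with $g=1_{\{0\}}$,
$$
\Pp_{-e_1}(|X_t|<r)\ge\tau(r)/8\ge c\,r^\alpha\qquad\text{for small }r .
$$
As in the proof of Theorem \ref{t3}(a), it follows that $p_t(-e_1,\cdot)\notin L^{p'}$ for $p=d/\alpha$.

\end{document}
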